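# Lattice packings of density $cn^22^{-n}$ for every symmetric convex body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every origin-symmetric convex body in $\mathbb R^n$ has a lattice packing of density at least $cn^22^{-n}$, as conjectured by Klartag. The best previous general bounds had order $n2^{-n}$ for lattice packings and $n\log n\,2^{-n}$ for translative packings. For unit balls of complex norms, the lattice can be taken to be a module over the Eisenstein integers.

## 1. Introduction

Let $\delta_L(K)$ be the largest density of a lattice packing of a convex body $K\subset\mathbb R^n$. For origin-symmetric $K$, the Minkowski–Hlawka theorem gives $\delta_L(K)\ge2^{-n}$. Schmidt [Sc] improved this to $cn2^{-n}$ in 1958, and to my knowledge this is still the best order known for general $K$. For packings by arbitrary translates, Schildkraut [S] obtained $(\frac12-o(1))n\log n\,2^{-n}$, extending work of Campos, Jenssen, Michelen and Sahasrabudhe.

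For the Euclidean ball, Klartag [K1] proved the bound $cn^22^{-n}$. Abuya, Gargava and Zhao [AGZ] gained a further factor $\log\log n$ in special dimensions, and Gargava, Gröbner and Simkin [GGS] did so in all dimensions. In the discussion after Theorem 1.2 of [K1], Klartag conjectured that the bound $cn^22^{-n}$ holds for every origin-symmetric convex body. We prove this conjecture.

**Theorem 1.** *There is an absolute constant $c>0$ such that every origin-symmetric convex body $K\subset\mathbb R^n$ admits a lattice $L$ with $L\cap K=\{0\}$ and $|K|\ge cn^2\operatorname{covol}(L)$. Hence $\delta_L(K)\ge cn^22^{-n}$.*

Applying this to $K-K$ and using the Rogers–Shephard inequality $|K-K|\le\binom{2n}{n}|K|$ gives $\delta_L(K)\ge cn^{5/2}4^{-n}$ for every convex body. In both settings the general lattice bound improves by a factor of order $n$, and the general translative bound by a factor of order $n/\log n$. We do not improve the bound for the Euclidean ball.

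**Theorem 2.** *Let $\omega=e^{2\pi i/3}$. If $K\subset\mathbb C^{n/2}$ is invariant under $-1$ and $\omega$, the lattice in Theorem 1 can be chosen to be a $\mathbb Z[\omega]$-module.*

**Method.** In outline, our argument resembles the one by which Tunali, Huang, Boutros and Narayanan [THBN], following Rogers, Loeliger and Erez–Litsyn–Zamir, construct good coverings over $\mathbb Z[\omega]$. Limited independence of the points of a random Construction A lattice gives an almost-solution, and a few further rounds remove the defect. We use the Haar-random lattice, which is the large-prime limit of that ensemble, and independence of order up to $n^{0.9}$.

Our random lattice has about $cn^2$ points in $K$. We push each of them out with a rank-one matrix. These pushes disturb the other points, and we repair the disturbance in $O(\log\log n)$ rounds. We analyse the procedure for a Poisson process (§5), then show that it behaves the same way for the lattice (§6).

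Several devices are borrowed. Lemma 3 is a variant of Petty's minimal surface area position. Lemma 5 uses Paouris's projection method. Lemma 7 is in the spirit of Schmidt's sieve (see also [K3]). Section 5 uses symmetrization, the cavity method, and staged corrections as in Kim and Roche's work on perceptrons. Section 6 uses Fourier mollification, as in the work of Kane, Nelson and Woodruff on limited independence.

## 2. Conventions and quoted results

The letters $c,C$ denote positive absolute constants. We first fix a small absolute constant $\varepsilon$, then a small $c_0$ depending on $\varepsilon$. We then take $n$ large, independently of $K$; bounded $n$ is covered by Minkowski–Hlawka. "With high probability" (whp) means with probability $1-o(1)$.

The Euclidean unit ball is $\mathbb B$. The space $\mathcal M$ of real $n\times n$ matrices carries the Hilbert–Schmidt inner product and norm $|\cdot|$. Put
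$$p=\lceil n^{0.8}\rceil,\qquad q=2\lceil n^{0.85}\rceil,\qquad \Lambda=2\lceil e^{(\log n)^{2/3}}\rceil,\qquad T=\lceil\log_4\log n\rceil .$$
Note that $\Lambda^{CT}=n^{o(1)}$.

In (F1)–(F4), $Y$ is an isotropic log-concave random vector in $\mathbb R^n$.

- **(F1)** (Letwin [L, Theorem 1.2]) $\operatorname{Var}\langle MY,Y\rangle\le8|M|^2$ for all $M\in\mathcal M$.
- **(F2)** (Klartag [K2], with Gromov–Milman) For 1-Lipschitz $f$, $\mathbb P(|f(Y)-\mathbb Ef(Y)|>t)\le Ce^{-ct/\sqrt{\log n}}$.
- **(F3)** (Paouris) $\|\,|Y|\,\|_{L^r}\le C(\sqrt n+r)$ for $r\ge1$.
- **(F4)** (Borell) If $\mathcal C$ is symmetric and convex with $\mathbb P(Y\notin\mathcal C)\le\theta\le\frac12$, then $\mathbb P(Y\notin t\mathcal C)\le(2\theta)^{(t+1)/2}$ for $t\ge1$. For a seminorm $f$ and $1\le s\le r$, $\|f(Y)\|_{L^r}\le C\frac rs\|f(Y)\|_{L^s}$.
- **(F5)** (Low $M^*$ estimate) Let $M^*(\mathcal C)$ be the spherical mean of the support function of a symmetric convex body $\mathcal C$. With probability at least $1-e^{-ck}$, a random subspace of codimension $k$ meets $\mathcal C$ inside $C\sqrt{n/k}\,M^*(\mathcal C)\mathbb B$.
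- **(F6)** (Siegel, Rogers [R]) Let $L$ be Haar-random of covolume $\Delta$, and let $s<n$. For integrable $f$, the expected sum of $f$ over linearly independent $s$-tuples in $L$ is $\Delta^{-s}\int f$.
- **(F7)** (Sharp Young inequality [B]) $\iint 1_{A_1}(x)1_{A_2}(y)1_{A_3}(x+y)\,dx\,dy\le(3/4)^{n/2}(|A_1||A_2||A_3|)^{2/3}$.

For (F3)–(F5), see [BGVV]. Up to its constant, (F1) also follows from the KLS theorem [BKL].

## 3. Geometry

Let $d(x)$ be the signed distance from $x$ to $\partial K$, negative inside $K$. It is even, convex and 1-Lipschitz. Its gradient $\nu(x)$ exists and is a unit vector almost everywhere. Put $w(t)=e^{-\max(t/2,\,2t)}$.

**Lemma 3.** *After a linear transformation of $K$,*
$$\int w(d(x))\,\nu\nu^\top dx=\frac{9|K|}{n}\,\mathrm{Id}.$$

*Proof.* For positive definite $\Sigma$, let
$$d_\Sigma(x)=\max_{\xi\ne0}\frac{\langle\xi,x\rangle-h_K(\xi)}{\langle\Sigma\xi,\xi\rangle^{1/2}},\qquad g_\Sigma(t)=\frac{|\{d_\Sigma\le t\}|}{|K|},$$
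where $h_K$ is the support function. Thus $d_\Sigma$ is the signed distance in the norm with unit ball $\Sigma^{1/2}\mathbb B$. The function $g_\Sigma$ is log-concave and $g_\Sigma(0)=1$.

Define $G(t)=\int_t^\infty w(s)\,ds/s$ for $t>0$ and $G(t)=\int_t^{-1}w(s)\,ds/s$ for $t<0$. Then $tG'(t)=-w(t)$ and $G\ge-2w$. We minimize
$$\Phi(\Sigma)=\frac1{|K|}\int G(d_\Sigma)\,dx-\frac9{2n}\log\det\Sigma\quad\text{subject to}\quad g_\Sigma(1)\ge e .$$
The integral is finite, since the singularity of $G$ is logarithmic. If $\theta^{-2}\Sigma\preceq\Sigma'\preceq\theta^2\Sigma$, then $d_{\Sigma'}/d_\Sigma\in[1/\theta,\theta]$. Together with $tG'=-w$, this gives continuity of $\Phi$ and justifies differentiation under the integral.

The constraint implies $g_\Sigma(t)\le e^t$ for $t\le0$, so $\int_Kw(d_\Sigma)\le2|K|$. Hence
$$\Phi(\Sigma)\ge G(1)(g_\Sigma(1)-1)-4-\tfrac9{2n}\log\det\Sigma .$$
Since $g_\Sigma(1)\ge c_K\|\Sigma\|_{\rm op}^{1/2}$ for some $c_K>0$, the sublevel sets are compact and a minimizer exists. Change coordinates so that it is $\mathrm{Id}$.

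For almost every $x$ the maximizing unit vector $\xi$ is unique and equals $\nu(x)$. The derivative of $d_\Sigma(x)$ in a symmetric direction $S$ is then $-\frac12d(x)\langle S\nu,\nu\rangle$. So the derivative of $\Phi$ is
$$\frac1{2|K|}\int w(d)\langle S\nu,\nu\rangle\,dx-\frac9{2n}\operatorname{tr}S .$$
If $g_{\mathrm{Id}}(1)=e$, then $g_{\mathrm{Id}}(t)\le e^{t+1}$ for all $t$, and
$$|K|^{-1}\int w(d)\,dx=-\int w'(t)g_{\mathrm{Id}}(t)\,dt\le3e<9.$$
The feasible direction $S=\mathrm{Id}$ would then decrease $\Phi$. So the constraint is inactive and the derivative vanishes for all $S$. ∎

Fix this position. Then $d\mu=w(d)\,dx/(9|K|)$ is an even log-concave probability measure with $\int\nu\nu^\top d\mu=\mathrm{Id}/n$. For a unit vector $\theta$, integration by parts gives
$$1\le2\int|\langle\nu,\theta\rangle\langle x,\theta\rangle|\,d\mu,$$
so $\operatorname{Cov}\mu\succeq\frac n4\mathrm{Id}$ by Cauchy–Schwarz. Set
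$$D=(n\operatorname{Cov}\mu)^{-1/2},\qquad\tilde x=Dx,\qquad X_x=\nu(x)\tilde x^\top\in\mathcal M .$$
Then $\|D\|_{\rm op}\le2/n$, and $\sqrt n\,\tilde x$ is isotropic under $\mu$. We will deform the lattice by $x\mapsto x+B\tilde x$. By convexity,
$$d(x+B\tilde x)\ge d(x)+\langle X_x,B\rangle.\tag{1}$$

The next lemma says that the matrices $X_x$ spread over about $n^2$ dimensions, whatever $K$ is.

**Lemma 4.** *There are a subspace $H\subset\mathcal M$ orthogonal to $D$ and a set $\mathcal R$ with $\mu(\mathcal R^c)\le e^{-n^{0.4}}$ such that:*

*(a) for $x\in\mathcal R$, the projection $Z_x$ of $X_x$ onto $H$ satisfies $\frac12\le|Z_x|\le2$;*

*(b) $\int_{\mathcal R}\langle X_x,v\rangle^2d\mu\le2000|v|^2/n^2$ for all $v\in H$.*

*Proof.* Expectations here are with respect to $\mu$. For a positive semidefinite operator $Q$ on $\mathcal M$ and $u\in\mathbb R^n$, let $M_Q(u)$ be the $n\times n$ matrix of the quadratic form $\theta\mapsto\langle Q(\theta u^\top),\theta u^\top\rangle$. Its entries are quadratic forms in $u$, whose matrices are the $n\times n$ blocks of $Q$. Applying (F1) to each entry gives $\mathbb E|M_Q(\tilde x)-\mathbb EM_Q(\tilde x)|^2\le8\|Q\|_{\rm HS}^2/n^2$. Thus
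$$\mathbb E\|M_Q(\tilde x)\|_{\rm op}\le\|\mathbb EM_Q(\tilde x)\|_{\rm op}+3\|Q\|_{\rm HS}/n.\tag{2}$$

Let $\Gamma=\mathbb E[X_x\otimes X_x\,1_{|\tilde x|\le2}]$. Then $\mathbb EM_\Gamma(\tilde x)=\frac1n\mathbb E[\nu\nu^\top|\tilde x|^21_{|\tilde x|\le2}]\preceq4n^{-2}\mathrm{Id}$. Since $|\nu|=1$, (2) yields
$$\|\Gamma\|_{\rm HS}^2\le\mathbb E\langle\Gamma X_x,X_x\rangle\le4/n^2+3\|\Gamma\|_{\rm HS}/n .$$
Hence $\|\Gamma\|_{\rm HS}\le4/n$.

Let $P_0$ be the spectral projection of $\Gamma$ for eigenvalues above $2000/n^2$. Since $P_0\preceq n^2\Gamma/2000$, (2) gives $\mathbb E\|M_{P_0}(\tilde x)\|_{\rm op}\le16/2000$. Let $P$ project onto $\operatorname{range}P_0+\mathbb RD$, and put $H=\ker P$. Then (b) holds.

The difference $P-P_0$ is a projection of rank at most one, so it adds at most $1/n$ to the last expectation. The 1-Lipschitz function $f(u)=\max_{|\theta|=1}|P(\theta u^\top)|$ therefore has $\mathbb Ef(\tilde x)\le0.1$. Let $\mathcal R$ be the set where $\nu$ exists, $f(\tilde x)\le0.2$ and $0.9\le|\tilde x|\le1.1$. Then (a) holds, and (F2) bounds $\mu(\mathcal R^c)$. ∎

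The last lemma of this section is for lattice points very far from $K$. Let $\mathcal Z$ be the convex body with support function $h(\xi)=\|\langle\xi,\tilde x\rangle\|_{L^p(\mu)}$.

**Lemma 5.** *For a suitable $C$, the body $\mathcal C=C(\mathcal Z+pn^{-0.65}\mathbb B)$ satisfies $\mu(\tilde x\notin\mathcal C)\le e^{-20p}$.*

*Proof.* Compare the $L^p$ and $L^{\sqrt n}$ norms by (F4), average over the sphere, and use (F3). This gives
$$M^*(\mathcal Z)\le C\frac p{\sqrt n}\,n^{-1/4}\,\|\,|\tilde x|\,\|_{L^{\sqrt n}}\le Cpn^{-3/4}.$$
For a $p$-dimensional subspace $J$, take a $\frac12$-net of size at most $5^p$ in the unit ball of $(J,h)$. Markov's inequality gives $\mu(P_J\tilde x\notin C'P_J\mathcal Z)\le e^{-21p}$, where $C'=2e^{23}$.

By Fubini and (F3), outside a set of measure $e^{-20p}$ the point $u=\tilde x$ has two properties: $|u|\le Cp/\sqrt n$, and $P_Ju\in C'P_J\mathcal Z$ for at least half of all $J$. For such $u$, apply (F5) to $C'\mathcal Z+[-u,u]$, which has $M^*\le Cpn^{-3/4}$. We obtain $J$ and $u'\in C'\mathcal Z$ with $u-u'\in J^\perp$ and
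$$|u-u'|\le C\sqrt{n/p}\;pn^{-3/4}\le Cpn^{-0.65}.\qquad∎$$

## 4. The random lattice

Let $V=c_0n^2$, and let $L$ be Haar-random of covolume $|K|/V$. By symmetry we consider only points in a fixed open half-space; almost surely its boundary contains no nonzero lattice point. Let $\rho$ be the measure $(V/|K|)\,dx$ on this half-space. By (F6), $\rho$ gives the expected number of lattice points in a set, and
$$d\rho\le9V\,d\mu/w(d).\tag{3}$$
Define two subsets of the half-space:
$$\Omega=\{x\in\mathcal R:-6\log n\le d(x)\le\sqrt{\log n}\},$$
$$\Omega'=\{x:\sqrt{\log n}<d(x)\le p,\ |\tilde x|\le C_1(1+d(x)/\sqrt n)\}.$$
By (3), $\rho(\Omega)\le n^3$ and $1+\rho(\Omega')\le e^{3p}$.

Whp every lattice point in the half-space with $d\le p$ lies in $\Omega\cup\Omega'$. For $d\le\sqrt{\log n}$ this follows from (3) and Lemma 4. For larger $d$, use (F3) to choose the absolute constant $C_1$ so that $\mu(|\tilde x|>C_1(1+t/\sqrt n))\le e^{-3\sqrt n-3t}$, and sum (3) over the layers $t<d\le t+1$.

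For $x\in\Omega$ define a direction, a push and a tolerance:
$$z_x=Z_x/|Z_x|,\qquad a_x=(2|d(x)|+2)1_{d(x)\le4},\qquad\tau_x=\max(1,d(x)/4).$$
By (1) and Lemma 4(a), for $B\in H$,
$$\langle z_x,B\rangle\ge a_x-\tau_x\quad\Longrightarrow\quad x+B\tilde x\notin K.\tag{4}$$
We have $a_x\le\Lambda$ and $e^{8\tau_x}\le\Lambda$. For all $v\in\mathcal M$ with $|v|\le1$,
$$\int_\Omega(a_x^2+e^{-8\tau_x})\langle z_x,v\rangle^2d\rho\le\frac{\varepsilon^2}{100},\tag{5}$$
$$\int_\Omega\exp\big(n^{0.49}|\langle z_x,v\rangle|\big)\,d\rho\le n^3.\tag{6}$$
To see this, we may assume $v\in H$. Since $a_x^2+e^{-8\tau_x}\le Cw(d(x))$, (5) follows from (3) and Lemma 4(b) when $c_0$ is small. For (6), note that $|\langle z_x,v\rangle|\le2|v\tilde x|$. The seminorm $|v\tilde x|$ has second moment at most $1/n$, so (F4) and (3) apply.

Call $(x_1,\dots,x_r)\in\Omega^r$ *$k$-coherent* if $|\sum_i\pm z_{x_i}|^2>3k$ for some choice of signs.

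**Lemma 6.** *For $1\le r\le k\le n^{0.94}$, the $k$-coherent tuples have $\rho^r$-measure at most $e^{-kn^{0.01}}$.*

*Proof.* Fix the signs and let $S_i$ be the partial sums. If $|S_r|^2>3k$, expanding the first $|S_i|^2$ that exceeds $3k$ shows that
$$\sum_{i\le r}|\langle z_{x_i},S_{i-1}\rangle|\,1_{|S_{i-1}|^2\le3k}\ge k .$$
Multiply by $n^{0.49}/\sqrt{3k}\ge n^{0.02}/2$, exponentiate, and integrate in the order $x_r,\dots,x_1$ using (6). After summing over signs, the measure is at most $(2n^3)^ke^{-kn^{0.02}/2}$. ∎

Put $k_j=q(2\Lambda^{12})^{T-j}$ for $1\le j\le T$, so that $k_1\le n^{0.9}$. Let $\mathcal G$ be the event that every set consisting of at most $k_1$ points of $L\cap\Omega$ and at most one point of $L\cap\Omega'$ is linearly independent.

**Lemma 7.** *Let $0\le r\le k_1$ and $i\in\{0,1\}$. Let $N_{r,i}$ count the linearly independent tuples of lattice points in $\Omega^r\times(\Omega')^i$. Then $\mathbb E[N_{r,i}1_{\mathcal G^c}]\le e^{-n/10}$. In particular, $\mathbb P(\mathcal G^c)\le e^{-n/10}$.*

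*Proof.* Suppose $\mathcal G$ fails, and take the union of a counted tuple with a dependent set witnessing the failure. Extend the tuple to a maximal independent subset of this union, and append one further point of the union. This maps the counted tuples injectively to tuples of $s+1\le2k_1+2$ distinct lattice points of rank $s$, with at most two points in $\Omega'$ and the rest in $\Omega$. We bound the expected number of these.

Fix $s$ and the positions lying in $\Omega'$; there are at most $n^3$ choices. Fix also the primitive integer relation $\sum m_lx_l=0$, and let $Q=|m_{l_0}|=\max_l|m_l|$.

Such tuples correspond to injective homomorphisms from $\mathbb Z^{s+1}/\mathbb Zm\cong\mathbb Z^s$ to $L$. The standard generators other than the $l_0$-th span a subgroup of index $Q$. By (F6) and a change of variables, the expected count is $Q^{-n}$ times the $\rho^s$-measure of the allowed values of $(x_l)_{l\ne l_0}$. This is at most $Q^{-n}M$, where $M=n^{6k_1+6}e^{6p}=e^{o(n)}$.

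If $Q=1$, at least three coefficients are nonzero, because the points are distinct and lie in an open half-space. Applying (F7) in two of the corresponding variables improves the bound to $(3/4)^{n/2}M$. The total is at most
$$n^3M\Big(3^{2k_1+2}(3/4)^{n/2}+\sum_{Q\ge2}(3Q)^{2k_1+2}Q^{-n}\Big)\le e^{-n/10}.\qquad∎$$

## 5. The correction procedure

### Definition

A configuration $\eta$ consists of *real* points, with sign $s_x=1$, and *ghost* points, with sign $s_x=-1$. In the *lattice model* the real points are $L\cap\Omega$. In the *Poisson model* they form a Poisson process of intensity $\rho|_\Omega$. In both models the ghosts form an independent Poisson process of intensity $\rho|_\Omega$. Every point receives an independent uniform label $l_x\in[0,1)$.

Let $\mathcal I_j$ be the partition of $[0,1)$ into $16^{j-1}$ equal intervals. For $I\in\mathcal I_{j+1}$, let $I^+\in\mathcal I_j$ be the interval containing it. Call $E\subset[0,1)$ *$j$-admissible* if it is empty, or is the complement of a union of at most $T-j$ intervals from $\mathcal I_1\cup\dots\cup\mathcal I_T$.

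For $1\le j<T$, a *node of level $j+1$* is a pair $(E,I)$ with $E$ $(j+1)$-admissible and $I\in\mathcal I_{j+1}$. There are $e^{O(T^2)}\le\Lambda$ nodes.

For each node, every point receives an independent noise variable $\gamma$, where $\Lambda^3\gamma$ has density proportional to $(\sin t/t)^\Lambda$. Then
$$\mathbb E\gamma^2\le\Lambda^{-6},\qquad\mathbb P(|\gamma|>\Lambda^{-3})\le n^{-20}.$$
The density of $\gamma$ has Fourier support in $[-\Lambda^4,\Lambda^4]$. By Bernstein's inequality, its $i$-th derivative has $L^1$ norm at most $\Lambda^{4i}$.

Let $f_j(x,u)=\min\{(|u|-2^{-j-2}\tau_x)_+,\Lambda\}$. Define vectors in $H$ recursively by $B_0=0$ and
$$b_1(E)=\sum_{l_x\in E}s_xa_xz_x,\qquad B_j(E)=b_1(E)+\dots+b_j(E),$$
$$U_j(E,I)=B_j(E\setminus I)-B_{j-1}(E\setminus I^+),$$
$$b_{j+1}(E)=\sum_{I\in\mathcal I_{j+1}}\ \sum_{l_x\in E\cap I}s_x\,f_j\big(x,\langle z_x,U_j(E,I)\rangle+\gamma_{x,E,I}\big)\,z_x.\tag{7}$$
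The output is $B=B_T([0,1))$. Each point thus responds to a disturbance computed without the points in its own interval.

We also consider *perturbed runs*. These add a term $e$ with $|e|\le\Lambda^{-3}$ to the second argument of $f_j$ in (7). The term may depend on the node, on the position $x$, and on the points with labels in $E\setminus I$ together with their signs, labels and noise. In any run, $b_j(E)$ depends only on the points with labels in $E$.

### Analysis in the Poisson model

Let $N$ be the total number of points. Then $\|2N+1\|_{L^r}\le n^4$ for $r\le n$.

Put $R_j=n^{0.47}\Lambda^{-4j}\ge n^{0.46}$. For a random vector $U$, let $\|U\|_j$ be the infimum of the $\sigma>0$ such that
$$\mathbb Ee^{\langle v,U\rangle/\sigma}\le2e^{|v|^2}\quad\text{whenever }|v|\le R_j .$$
By convexity this is a seminorm, and $\|U\|_{j+1}\le\|U\|_j$. Using test vectors of length $\sqrt r$ gives
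$$\|\langle v,U\rangle\|_{L^r}\le2\sqrt r\,|v|\,\|U\|_j\qquad(2\le r\le n^{0.92}).\tag{8}$$

**Proposition 8.** *Let $b,b'$ be two runs, possibly perturbed, on the same Poisson configuration. Let $E,E'$ be $j$-admissible, and suppose $\max(|E\triangle E'|,\Lambda^{-2})\le\alpha\le1$. Then*
$$\|b_j(E)-b_j'(E')\|_j\le\varepsilon4^{-j}\sqrt\alpha .$$

Taking $E'=\emptyset$ and $\alpha=1$ gives $\|b_j(E)\|_j\le\varepsilon4^{-j}$. In particular $\|B\|_T\le\varepsilon/3$.

*Proof.* We start with a general estimate. Let $\Delta=\sum_{l_x\in I}s_x\lambda_xz_x$. Suppose $|\lambda_x|\le\Lambda$, and that $\lambda_x$ depends only on the position, label and noise of $x$ and on the configuration $\mathcal F$ outside $I$. Fix a unit vector $v$ and put
$$\psi(x)=\int_I\mathbb E_\gamma\lambda_x^2\,dl,\qquad W=\int_\Omega\psi(x)\langle z_x,v\rangle^2d\rho .$$
For $0\le t\le n^{0.48}/\Lambda$, the Poisson exponential formula gives
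$$\log\mathbb E[e^{t\langle v,\Delta\rangle}\mid\mathcal F]=2\int_\Omega\int_I\mathbb E_\gamma\big[\cosh(t\lambda_x\langle z_x,v\rangle)-1\big]dl\,d\rho\le2t^2W+o(1).\tag{9}$$
Here we used $\cosh y-1\le y^2$ on the set where $|\langle z_x,v\rangle|\le n^{-0.48}$. By (6), the remaining set contributes at most $2n^3e^{1-n^{0.01}}$.

For $j=1$, take $I=[0,1)$. Then (5) gives $W\le\alpha\varepsilon^2/100$, and (9) proves the claim.

Assume the claim up to level $j$. Fix $I\in\mathcal I_{j+1}$, and let $\Delta$ be its contribution to $b_{j+1}(E)-b_{j+1}'(E')$. There are $16^j$ intervals, so it suffices to prove
$$\|\Delta\|_{j+1}\le\sigma:=\varepsilon4^{-j-1}16^{-j}\sqrt\alpha .$$
Note that $\sigma\ge\Lambda^{-2}$.

Let $U=U_j(E,I)$ and $U'=U_j'(E',I)$. Both are determined by $\mathcal F$. We have
$$U=b_j(E\setminus I)+B_{j-1}(E\setminus I)-B_{j-1}(E\setminus I^+),\qquad|I^+|=16^{1-j}.$$
The induction hypothesis therefore gives
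$$\|U\|_j,\ \|U'\|_j\le\sigma_j:=3\varepsilon4^{-j},\qquad\|U-U'\|_j\le\sqrt\alpha.\tag{10}$$

Write $u=\langle z_x,U\rangle$, $u'=\langle z_x,U'\rangle$ and
$$\chi_x=\frac{|u|+|u'|}{\sigma_j}+\frac{|u-u'|}{\sqrt\alpha}.$$
Both $f_j(x,u)$ and $f_j(x,u')$ vanish unless $\chi_x\ge\kappa_j\tau_x$, where $\kappa_j=2^j/(12\varepsilon)$. Since $f_j$ is 1-Lipschitz in $u$,
$$\begin{aligned}\psi(x)&\le3\alpha f_j(x,u)^2+3\big(f_j(x,u)-f_j(x,u')\big)^2+48\Lambda^{-6}\\&\le6\alpha\chi_x^2\,1_{\chi_x\ge\kappa_j\tau_x}+48\Lambda^{-6}\\&\le e^{-112}\sigma^2e^{2\chi_x}e^{-8\tau_x}.\end{aligned}\tag{11}$$
For the last line, the first term is at most $12\alpha e^{-\kappa_j/2}e^{2\chi_x}e^{-8\tau_x}$. For small $\varepsilon$, we have $12\alpha e^{-\kappa_j/2}\le\frac12e^{-112}\sigma^2$ simultaneously for all $j$. The second term is absorbed because $\sigma^2e^{-8\tau_x}\ge\Lambda^{-5}$.

Let $1\le r\le r_0:=\lfloor R_j^2/108\rfloor$. Suppose $(x_1,\dots,x_r)$ is not $r$-coherent. For any $U^*$ with $\|U^*\|_j\le1$, summing over signs gives
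$$\mathbb E\exp\Big(6\sum_i|\langle z_{x_i},U^*\rangle|\Big)\le2^{r+1}e^{108r}\le e^{110r}.$$
By (10) and Hölder's inequality, $\mathbb Ee^{2\sum_i\chi_{x_i}}\le e^{110r}$.

Expand $W^r$ as an integral over $\Omega^r$. On the non-coherent tuples use (11) and (5). On the coherent ones use $\psi\le\Lambda^2$ and Lemma 6. This gives
$$\mathbb EW^r\le(e^{-2}\sigma^2)^r+\Lambda^{2r}e^{-rn^{0.01}}\le(\sigma^2/2)^r .$$
Also $W\le\Lambda^3$ always, by (5). For $0\le t\le R_{j+1}$, (9) now yields
$$\mathbb Ee^{t\langle v,\Delta\rangle/\sigma}\le(1+o(1))\Big(e^{t^2}+\sum_{r>r_0}\frac{(2t^2\Lambda^7)^r}{r!}\Big)\le2e^{t^2},$$
because $2t^2\Lambda^7\le2R_j^2/\Lambda=o(r_0)$. ∎

For a real point $x$, let $I_j\in\mathcal I_j$ be the interval containing $l_x$. Put $u_{x,j}=\langle z_x,U_j([0,1),I_{j+1})\rangle$, and let $\gamma_{x,j}$ be the noise of $x$ at that node. In either model, define the residual $\zeta_x$ by
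$$\langle z_x,B\rangle=a_x+\sum_{j=1}^{T-1}\big(u_{x,j}+f_j(x,u_{x,j}+\gamma_{x,j})\big)+\zeta_x.\tag{12}$$
With $m=2\lceil5\log n\rceil$, put
$$\Psi=\sum_{x\text{ real}}\Big[(4\zeta_x)^m+\sum_{j<T}(u_{x,j}/\Lambda)^m\Big].$$

**Lemma 9.** *In the Poisson model, $\mathbb E\Psi=o(1)$.*

*Proof.* By the Mecke formula, it suffices to add a fixed real point $x$, with fixed label and noise, to a Poisson configuration $\eta$, and to bound its expected contribution by $n^{-9}$.

The vectors $U_j([0,1),I_{j+1})$ are unaffected by adding $x$, and their sum telescopes to $B_{T-1}(I_T^c)$. By (8) and (10), $\|u_{x,j}/\Lambda\|_{L^m}=o(1)$.

In the run on $\eta\cup\{x\}$, the terms belonging to $x$ contribute a vector $\beta z_x$ to $U_j(E,I)$, with $|\beta|\le2T\Lambda\le\Lambda^2$. The number $\beta$ depends only on points with labels in $E\setminus I$. Define a perturbed run $B'$ on $\eta$ by letting $e$, at position $y$, be $\beta\langle z_x,z_y\rangle$ truncated to $[-\Lambda^{-3},\Lambda^{-3}]$.

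By (6), with probability at least $1-e^{-n^{0.4}}$ every $y\in\eta$ has $|\langle z_x,z_y\rangle|\le\Lambda^{-5}$, so no truncation occurs. On that event, induction on the level shows that $B_j'(E)$ is the corresponding vector of the run on $\eta\cup\{x\}$, with the terms belonging to $x$ omitted. Hence
$$\zeta_x=\big\langle z_x,\;B_T'([0,1))-B_{T-1}(I_T^c)\big\rangle .$$
By Proposition 8, the vector on the right has $\|\cdot\|_T\le3\varepsilon4^{-T}\le1/\log n$.

On the exceptional event, use $|\zeta_x|\le\Lambda^2N$ and Cauchy–Schwarz. Together with (8), this gives $\|\zeta_x\|_{L^m}=o(1)$. The expected contribution of $x$ is therefore at most $Te^{-m}\le n^{-9}$. ∎

## 6. Transfer to the lattice

The *$j$-record* of a point consists of its position, sign and label, and the coefficients it receives in (7) at nodes of level at most $j$. It does not include the noise variables themselves. Each of $B_j(E)$ and $U_j(E,I)$ has the form $\sum_x\beta_xz_x$, where $\beta_x$ is a function of the $j$-record of $x$ and $|\beta_x|\le\Lambda^2$.

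Let $y\in\Omega'\cup\{*\}$ be a parameter, where $*$ is a dummy symbol. A *$j$-polynomial* of degree $k$ and height $h$ is a function
$$F(y,\eta)=\sum_{r=0}^k\ \sum_{x_1,\dots,x_r\in\eta\text{ distinct}}\phi_r(y;\ j\text{-records of }x_1,\dots,x_r),\qquad\sum_r\sup|\phi_r|\le h .$$
Sums over tuples with repetitions can be put in this form at the cost of a factor $k^k$ in the height. Define
$$\mathbf L(F)=\mathbb E\Big[1_{\mathcal G}\Big(F(*,\eta)+\sum_{y\in L\cap\Omega'}F(y,\eta)\Big)\Big]\quad\text{in the lattice model,}$$
$$\mathbf P(F)=\mathbb E\Big[F(*,\eta)+\int_{\Omega'}F(y,\eta)\,d\rho(y)\Big]\quad\text{in the Poisson model.}$$

**Proposition 10.** *Let $1\le j\le T$. Every $j$-polynomial $F$ of degree at most $k_j$ and height $h$ satisfies $|\mathbf L(F)-\mathbf P(F)|\le he^{-\Lambda k_j}$.*

*Proof.* For $j=1$, split each tuple into real and ghost points, and integrate out the labels and the ghosts. This costs a factor at most $(2n^3)^{k_1}$. On $\mathcal G$, all the remaining lattice tuples are linearly independent. By (F6), the expected sum over independent tuples, without the factor $1_{\mathcal G}$, equals the Poisson value. Lemma 7 bounds the difference by $2h(2n^3)^{k_1}e^{-n/10}$, which suffices.

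Assume the claim for $j$. Put $k=k_{j+1}$ and $k'=\Lambda^{12}k=k_j/2$, an even integer. It suffices to treat $F=\sum_{x_1,\dots,x_r}\phi$ for a single $r\le k$, with $|\phi|\le1$.

Fix a tuple. Let $u$ list the numbers $\langle z_{x_i},U_j(E,I)\rangle$, over all $i$ and all nodes of level $j+1$ with $l_{x_i}\in E\cap I$. It has at most $\Lambda k$ coordinates. Averaging over the noise of level $j+1$ changes neither $\mathbf L(F)$ nor $\mathbf P(F)$. It replaces $\phi$ by a function $\bar\phi$ of $y$, the $j$-records of the tuple, and $u$.

As a function of $u$, $\bar\phi$ is a convolution with the noise density, so $|\partial_u^\beta\bar\phi|\le\Lambda^{4|\beta|}$ for every multi-index $\beta$. It therefore differs from its Taylor polynomial of degree $k'-1$ at $u=0$ by at most
$$\frac{(\Lambda^4\|u\|_{\ell_1})^{k'}}{k'!}\le\frac{\Lambda^{4k'}}{k'!}\sum_{\text{signs}}\Big(\sum_i\pm u_i\Big)^{k'} .$$
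Let $F_0$ be the sum over tuples of the Taylor polynomials, and $F_1$ the sum over tuples of the right-hand side. Both are $j$-polynomials of degree at most $k+k'\le k_j$ and height at most $n^{Ck'}$. By induction,
$$\begin{aligned}|(\mathbf L-\mathbf P)(F)|&\le|(\mathbf L-\mathbf P)(F_0)|+|(\mathbf L-\mathbf P)(F_1)|+2\mathbf P(F_1)\\&\le e^{-\Lambda k'}+2\mathbf P(F_1).\end{aligned}\tag{13}$$

It remains to bound $\mathbf P(F_1)$, which involves only the Poisson model. Fix a node $(E,I)$ of level $j+1$. Consider all signed sums $v=\sum\pm z_x$ of at most $k$ distinct points with labels in $I$. There are at most $(2N+1)^k$ of them. Let $S=\max|v|$ and $Y_{E,I}=\max|\langle v,U_j(E,I)\rangle|$.

We have $S\le k$, and Lemma 6 gives $\mathbb P(S^2>3k)\le k2^ke^{-kn^{0.01}}$. Since $k'/k=n^{o(1)}$, it follows that $\|S\|_{L^{4k'}}\le C\sqrt k$.

The vector $U_j(E,I)$ is independent of the points with labels in $I$. Condition on those points, bound the $2k'$-th power of the maximum by the sum of the powers, and use (8) and (10). By Cauchy–Schwarz and $n^{4k/k'}\le2$,
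$$\|Y_{E,I}\|_{L^{2k'}}\le C\sqrt{kk'},\qquad\text{and hence}\qquad\|N^{k/k'}Y_{E,I}\|_{L^{k'}}\le C\sqrt{kk'} .$$
Every tuple has $\|u\|_{\ell_1}\le\sum_{E,I}Y_{E,I}$, a sum of at most $\Lambda$ terms. Using $k'!\ge(k'/e)^{k'}$, we get
$$\mathbf P(F_1)\le e^{3p}\,2^{\Lambda k}\big(C\Lambda^5\sqrt{k/k'}\big)^{k'}=e^{3p}\,2^{\Lambda k}(C/\Lambda)^{k'}\le e^{-k'} .$$
Thus (13) is at most $e^{-\Lambda k}$. ∎

## 7. Proof of Theorem 1

Work in the lattice model, and set $B=0$ off $\mathcal G$. We apply Proposition 10 to $T$-polynomials of degree at most $q$ and height at most $n^{Cq}$. The error is then at most $e^{-\Lambda q/2}$. A function of $\eta$ alone is regarded as supported on $y=*$.

**Size of $B$.** Transferring (8) gives
$$\|\langle v,B\rangle\|_{L^r}\le\varepsilon\sqrt r\,|v|\qquad(r\text{ even},\ 2\le r\le q).\tag{14}$$
In particular $\mathbb E|B|^2\le2\varepsilon^2n^2$, so $|B|\le n$ with probability at least $0.9$.

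Split $B$ into $\lceil n/q\rceil^2$ blocks with at most $q$ rows and columns. The operator norm of a block is at most twice a maximum over $9^{2q}$ unit linear functionals. By (14), its $L^q$ norm is at most $C\sqrt q$. Summing squares gives $\mathbb E\|B\|_{\rm op}^2\le Cn^2/q$. Hence $\|B\|_{\rm op}\le n^{0.6}$ whp.

The same net argument, applied to blocks of $q$ coordinates, gives $\|\,|Bu|\,\|_{L^q}\le C\varepsilon\sqrt n\,|u|$ for each fixed $u$. By (F3), $\mathbb E\int|B\tilde x|^pd\mu\le(C\varepsilon p)^p$. So whp
$$\sup_{u\in\mathcal Z}|Bu|\le\|\,|B\tilde x|\,\|_{L^p(\mu)}\le C\varepsilon p .$$
For the body $\mathcal C$ of Lemma 5, it follows that whp
$$\sup_{u\in\mathcal C}|Bu|\le C\varepsilon p+Cpn^{-0.05}<p.\tag{15}$$

**Points of $\Omega$.** The function $\Psi$ is a nonnegative $T$-polynomial of degree at most $m+1$. By Lemma 9 and Proposition 10, $\Psi<1$ whp. Also, whp $|\gamma_{x,j}|\le\Lambda^{-3}$ for all real $x$ and all $j$. Then $|\zeta_x|<1/4$ and $|u_{x,j}|<\Lambda$, so
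$$u_{x,j}+f_j(x,u_{x,j}+\gamma_{x,j})\ge-2^{-j-2}\tau_x-\Lambda^{-3}.$$
By (12), $\langle z_x,B\rangle\ge a_x-\tau_x$. By (4), $x+B\tilde x\notin K$ for all $x\in L\cap\Omega$.

**Points of $\Omega'$.** Let $r(y)=2\lceil d(y)+2\log n\rceil\le q$, and put
$$F(y,\eta)=\big(\langle X_y,B\rangle/d(y)\big)^{r(y)},\qquad F(*,\eta)=0.$$
On $\Omega'$ we have $\sqrt{r(y)}\,|\tilde y|/d(y)\le C$. By (8), the Poisson expectation of $F(y,\cdot)$ is at most $(C\varepsilon)^{r(y)}\le n^{-4}e^{-2d(y)}$. By (3), $\mathbf P(F)=o(1)$, and hence $\mathbf L(F)=o(1)$. So whp $|\langle X_y,B\rangle|<d(y)$ for all $y\in L\cap\Omega'$. By (1), $y+B\tilde y\notin K$ for these points.

**Points with $d>p$.** Let $t\ge1$ be an integer. By (3), Lemma 5 and (F4), the expected number of lattice points with $tp<d(x)\le(t+1)p$ and $\tilde x\notin t\mathcal C$ is at most $9Ve^{2(t+1)p}e^{-9(t+1)p}$. The sum over $t$ is $o(1)$. For all other points in these layers, (15) gives $|B\tilde x|<tp<d(x)$, so $x+B\tilde x\notin K$.

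**Conclusion.** With positive probability all these events hold. Then $A=\mathrm{Id}+BD$ maps every nonzero point of $L$ outside $K$. It is invertible, since $\|BD\|_{\rm op}\le2n^{-0.4}$.

Because $B\in H$ and $H\perp D$, we have $\operatorname{tr}(BD)=0$. Also $|BD|\le2$. Therefore
$$(\det A)^2\le\exp\big(\operatorname{tr}(A^\top A)-n\big)=e^{|BD|^2}\le e^4 .$$
The lattice $AL$ meets $K$ only at $0$ and has covolume at most $e^2|K|/(c_0n^2)$. The translates of $\frac12K$ by $AL$ form a packing of density at least $e^{-2}c_0n^22^{-n}$. ∎

## 8. Proof of Theorem 2

Bounded $n$ is covered by the first-moment Minkowski–Hlawka argument over $\mathbb Z[\omega]$, and for $n=2$ by John's theorem. For large $n$, four changes are needed.

1. In Lemma 3, minimize only over $\Sigma$ commuting with $\omega$. The change of coordinates is then complex-linear. The matrix $\int w(d)\nu\nu^\top$ commutes with $\omega$, so the restricted derivative condition gives the same conclusion. The matrix $D$ is complex-linear.

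2. Let $\Pi$ be the average of conjugation by $1,\omega,\omega^2$, which is the orthogonal projection onto complex-linear matrices. Since $X_{\omega x}=\omega X_x\omega^{-1}$, it commutes with $\Gamma$ and $P$. Also $|\Pi X_x|^2=|\tilde x|^2/2$. Replace $H$ by $\Pi H\subset H$. On $\mathcal R$ we get $|Z_x|^2\ge0.9^2/2-0.2^2>1/4$, so Lemma 4 still holds.

3. Take $L$ to be a Haar-random $\mathbb Z[\omega]$-lattice. Formula (F6) holds for $\mathbb C$-linearly independent $s$-tuples with $s<n/2$ [Ki]. Replace the half-space by the sector $0<\arg x_1<\pi/3$, and read linear independence over $\mathbb C$.

4. In Lemma 7, take primitive relations over the principal ideal domain $\mathbb Z[\omega]$. The Jacobian is again $Q^n$. Now $Q^2$ is an integer, and there are at most $(CQ^2)^{s+1}$ relations for each $Q$. If $Q=1$, the nonzero coefficients are units. There are at least three of them, because no two points of the sector differ by a unit factor. Thus (F7) applies as before.

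The rest of the proof is unchanged. The map $A=\mathrm{Id}+BD$ is complex-linear, so $AL$ is a $\mathbb Z[\omega]$-lattice. ∎

## References

- [AGZ] E. B. Abuya, N. Gargava, Y. Zhao, *Stochastically evolving ellipsoids with symmetries*, arXiv:2606.05105.
- [B] W. Beckner, *Inequalities in Fourier analysis*, Ann. of Math. 102 (1975).
- [BGVV] S. Brazitikos, A. Giannopoulos, P. Valettas, B.-H. Vritsiou, *Geometry of Isotropic Convex Bodies*, AMS, 2014.
- [BKL] P. Bizeul, B. Klartag, J. Lehec, *Presenting a proof of the Kannan–Lovász–Simonovits conjecture*, arXiv:2610.05474.
- [GGS] N. Gargava, M. Gröbner, M. Simkin, *A cyclotomic gluing construction for lattice sphere packings*, arXiv:2610.12619.
- [K1] B. Klartag, *Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid*, Invent. Math. (2026), arXiv:2504.05042.
- [K2] B. Klartag, *Logarithmic bounds for isoperimetry and slices of convex sets*, Ars Inven. Anal. (2023).
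- [K3] B. Klartag, *Poisson approximation of random lattices*, arXiv:2605.10479.
- [Ki] S. Kim, *Adelic Rogers integral formula*, J. London Math. Soc. (2024).
- [L] B. Letwin, *The KLS constant is $O(\log^{1/4}n)$*, arXiv:2607.24164.
- [R] C. A. Rogers, *Mean values over the space of lattices*, Acta Math. 94 (1955).
- [S] C. Schildkraut, *Lower bounds for sphere packing in arbitrary norms*, arXiv:2406.07479.
- [Sc] W. M. Schmidt, *The measure of the set of admissible lattices*, Proc. AMS 9 (1958); *On the Minkowski–Hlawka theorem*, Illinois J. Math. 7 (1963).
- [THBN] N. E. Tunali, Y.-C. Huang, J. J. Boutros, K. R. Narayanan, *Lattices over Eisenstein integers for compute-and-forward*, arXiv:1404.1312.
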